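\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\FJ}{\mathrm{FJRW}}
\newcommand{\Lag}{\operatorname{Lag}}
\newcommand{\Opp}{\operatorname{Opp}}
\newcommand{\Av}{\operatorname{Av}}
\renewcommand{\Re}{\operatorname{Re}}
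\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[LG/CY correspondence without quantization]{The Landau--Ginzburg/Calabi--Yau correspondence without quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The Gromov--Witten (GW) invariants of a Calabi--Yau variety are defined one degree at a time, but their generating functions are expected to be global objects. Each should be the expansion, at one boundary point, of a multivalued function on the K\"ahler moduli space. Two conjectures make this precise \cite{BCOV,CR}.

\smallskip
\noindent{\bf Modularity:} {\em The genus $g$ GW potential has a non-holomorphic completion which is single valued on the K\"ahler moduli space.}

\smallskip
\noindent{\bf Landau--Ginzburg/Calabi--Yau (LG/CY) correspondence:} {\em For a hypersurface, analytic continuation to the Gepner point, followed by a quantized symplectic transformation, turns the GW potentials into the FJRW potentials of the defining polynomial.}
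\smallskip

Iritani, Milanov, Ruan and Shen \cite{IMRS} proved both for the maximal quotients of Fermat hypersurfaces. The quintic threefold itself took ten more years. Its polynomial structure and anomaly equations are due to Chang--Guo--Li \cite{CGL1,CGL2} and Guo--Janda--Ruan \cite{GJR1}. Its all-genus LG/CY correspondence has just been established in \cite{GJR2} and \cite{MSP}.

In all these results the genus $g$ potential must be corrected by a sum over Feynman graphs. The correction involves every lower genus, as well as auxiliary functions called anti-holomorphic generators. In \cite[Remark 2.3]{IMRS} the authors ask for an understanding of these generators that would bring the subject closer to number theory. For elliptic modular forms there is a classical answer, which goes back to Hecke \cite{He}: the completion of $E_2$ is an average of translates of $E_2$.

We show that the same holds for the quintic, although its period domain is not Hermitian symmetric and its monodromy group is thin \cite{BT}. The LG/CY correspondence is a special case. {\em In every genus, the FJRW potential is the arithmetic mean of the analytic continuations of the GW potential of that genus.} Neither quantization nor lower genera appear.

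To state this, write the K\"ahler moduli space of the quintic as $[\D/\Gamma]$, where $\D$ is the hyperbolic disc and $\Gamma$ is the triangle group $(5,\infty,\infty)$. Let $o\in\D$ lie over the Gepner point, and let $T\in\Gamma$ generate the stabilizer of a large radius cusp. Let $P_g^{\GW}$ and $P_g^{\FJ}$ be the genus $g$ potentials in the normalization \eqref{eq:P} of Yamaguchi and Yau. They are germs at that cusp and at $o$ respectively. For $\tau'\in\D$ put
\[
\Gamma_R(\tau')=\{\gamma\in\Gamma:\ \operatorname{dist}(\tau',\gamma\tau')\le R\}.
\]

\begin{theorem}\label{thm:main}
The following statements hold for the quintic threefold and every $g\ge1$.
\begin{enumerate}
\item $P_g^{\GW}$ and $P_g^{\FJ}$ extend to holomorphic functions on all of $\D$. Their $\Gamma$-translates are uniformly bounded on compact sets.
\item Locally uniformly in $\tau\in\D$,
\[
P_g^{\FJ}(\tau)=\lim_{R\to\infty}\frac1{|\Gamma_R(o)|}\sum_{\gamma\in\Gamma_R(o)}P_g^{\GW}(\gamma\tau),
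\qquad
P_g^{\GW}(\tau)=\lim_{n\to\infty}P_g^{\FJ}(T^n\tau).
\]
\item For every centre $\tau'\in\D$ the limit
\[
\widehat P_g(\tau,\tau')=\lim_{R\to\infty}\frac1{|\Gamma_R(\tau')|}\sum_{\gamma\in\Gamma_R(\tau')}P_g^{\GW}(\gamma\tau)
\]
exists. On the whole bidisc it is holomorphic in $\tau$, anti-holomorphic in $\tau'$, and invariant under the diagonal action of $\Gamma$. Its restriction to the diagonal is the non-holomorphic amplitude of \cite{BCOV,YY}.
\item For every $N$ there are finitely many $\gamma_j\in\Gamma$ and weights $w_j>0$ with $\sum w_j=1$ such that $P_g^{\FJ}-\sum_jw_j\,P_g^{\GW}\circ\gamma_j$ vanishes to order at least $N$ at $o$ for all $g\le N$.
\end{enumerate}
\end{theorem}

By (1), $P_g^{\GW}$ is a power series in the cusp parameter of $\Gamma$ which converges on the whole unit disc. For $g\ge2$ each of its coefficients is a finite linear combination of genus $g$ GW invariants. So every term of the sums above is given by a convergent series in those invariants.

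Our strategy has three steps. The first is a global theorem on the Hodge filtration of the mirror quintic (Theorem \ref{thm:opp}):
\begin{equation}\label{eq:key}
F^2(\tau)\cap\overline{F^2(\tau')}=0\qquad\text{for {\em all} }\tau,\tau'\in\D .
\end{equation}
For $\tau=\tau'$ this is the Hodge decomposition. In weight one its analogue follows from positivity, but here the Hermitian form on $F^2$ is indefinite. It follows from \eqref{eq:key} that the anti-holomorphic generators are {\em bounded} anti-holomorphic functions of $\tau'$. The second step deduces a mean value theorem for orbits of the monodromy group (Theorem \ref{thm:mean}). The third step applies it to the potentials, which depend on a polarization in the way described in \cite{Wi,ABK,CI,IMRS}.

The closest earlier work on \eqref{eq:key} is that of Filip \cite{Fi}. He proved a conjecture of Eskin--Kontsevich--M\"oller--Zorich \cite{EKMZ}, namely that the {\em real} Lagrangian attached to the large radius limit is transverse to every $F^2(\tau)$. The GW half of (1) can also be deduced from his results. We use his hypothesis and his idea of a gradient flow. The complex Lagrangians in \eqref{eq:key} lead to functions which may have additional critical points, and a further argument is needed.

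The mean value theorem holds for all seven thin hypergeometric families. When the monodromy group is a lattice, we prove a weighted version by a different method, in any dimension and with any number of moduli (Theorem \ref{thm:lattice}). Together these cover all fourteen hypergeometric families.

We do not prove the modularity conjecture for arbitrary Calabi--Yau varieties. The results of \cite{CGL1,CGL2,GJR2,Zi,GR}, recalled in Theorem \ref{thm:input}, are inputs to Theorem \ref{thm:main}. Sections 2--5 do not use them.

The article is organized as follows. Section 2 sets up quasi-modular forms, and Section 3 reviews genus zero. Sections 4 and 5 contain the first two steps. The main theorem is proved in Section 6. An estimate for lattice points is left to the appendix.

\section{Global B-model and quasi-modular forms}

Let $\cM=[\widetilde\cM/\Gamma]$, where $\widetilde\cM$ is a connected and simply connected complex manifold. Consider a polarized real variation of Hodge structure of weight $k$ on $\cM$. It consists of a real vector space $V$ with a polarization $Q$, an action of $\Gamma$ on $(V,Q)$, and Hodge filtrations $F^\bullet(\tau)$ of $V_\C$ with $F^\bullet(\gamma\tau)=\gamma F^\bullet(\tau)$.

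A decreasing filtration $U^\bullet$ of $V_\C$ is {\em opposite} at $\tau$ if
\[
Q(U^p,U^{k+1-p})=0,\qquad V_\C=F^p(\tau)\oplus U^{k+1-p}\qquad\text{for all }p .
\]
Let $\Opp(\tau)$ be the set of these filtrations, and let $\mathfrak g=\bigoplus\mathfrak g^{r,-r}$ be the Lie algebra of $\operatorname{Aut}(V_\C,Q)$ with its Hodge decomposition at $\tau$. The unipotent radical of the stabilizer of $F^\bullet(\tau)$ acts simply transitively on $\Opp(\tau)$. Hence
\begin{equation}\label{eq:cell}
\bigoplus_{r>0}\mathfrak g^{r,-r}\ \xrightarrow{\ \sim\ }\ \Opp(\tau),\qquad x\mapsto e^x\,\overline{F^\bullet(\tau)} .
\end{equation}

\begin{definition}
An {\em amplitude} is a $\Gamma$-invariant holomorphic function $\cA(\tau,U)$ on the set of pairs with $U\in\Opp(\tau)$. Its {\em holomorphic limit} at a fixed filtration $U$ is $\tau\mapsto\cA(\tau,U)$. Its {\em completion} is the $\Gamma$-invariant function $\tau\mapsto\cA(\tau,\overline{F^\bullet(\tau)})$.
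\end{definition}

Holomorphic limits of amplitudes that are polynomial on each $\Opp(\tau)$ are quasi-modular forms of weight zero in the sense of \cite{IMRS}. Other weights are obtained by multiplying by modular forms. Since
\begin{equation}\label{eq:translate}
\cA(\gamma\tau,U)=\cA(\tau,\gamma^{-1}U),
\end{equation}
the branches of a holomorphic limit are the holomorphic limits at the points of the orbit $\Gamma U$.

\begin{example}
For elliptic curves an opposite filtration is a point $u\in\mathbb P^1\setminus\{\tau\}$. The function $E_2(\tau)+\frac{6}{\pi i(\tau-u)}$ is invariant of weight two under the diagonal action of $SL_2(\Z)$. It equals $E_2$ at $u=\infty$, a translate of $E_2$ at each $u\in\Q$, and $E_2-3/(\pi\Im\tau)$ at $u=\bar\tau$. It is bounded and holomorphic for $u$ in the lower half plane. So the completion is the Poisson mean of its values on $\R$.
\end{example}

In weight three, the potentials will depend only on the middle step $\Lambda=U^2$. Let $\Lag$ be the Lagrangian Grassmannian of $V_\C$. We call $\Lambda\in\Lag$ {\em opposite} at $\tau$ if $\Lambda\cap F^2(\tau)=0$. A {\em reduced amplitude} is a $\Gamma$-invariant holomorphic function on the set of all pairs $(\tau,\Lambda)$ with $\Lambda$ opposite at $\tau$.

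\section{The B-model at genus zero}

From now on, except in \S\ref{sec:lattice}, the weight is three, the Hodge numbers are $(1,1,1,1)$, and $\Gamma$ is a Fuchsian group of finite covolume acting on $\widetilde\cM=\D$.

\subsection{The Gauss--Manin connection}
Along a path in $\D$, choose unit vectors $e_3\in V^{3,0}$ and $e_2\in V^{2,1}$ which are parallel for the Chern connections of the Hodge bundles. Put $e_1=\bar e_2$ and $e_0=\bar e_3$. As functions with values in $V_\C$, they satisfy
\begin{equation}\label{eq:GM}
\dot e_3=\beta e_2,\qquad \dot e_2=\bar\beta e_3+\sigma e_1,\qquad \dot e_1=\bar\sigma e_2+\beta e_0,\qquad \dot e_0=\bar\beta e_1 .
\end{equation}
Here $\beta$ and $\sigma$ are components of the Higgs field, evaluated on the velocity. They are holomorphic $1$-forms with values in $\operatorname{Hom}(V^{3,0},V^{2,1})$ and $\operatorname{Hom}(V^{2,1},V^{1,2})$. Let $\|\beta\|$ and $\|\sigma\|$ be their pointwise norms for the hyperbolic metric. Both are bounded above, by the distance decreasing property of period maps \cite[\S3]{Sch}. We consider the condition
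\[
\text{(A)}\qquad \inf_{\D}\|\sigma\|>0\quad\text{and}\quad\beta\not\equiv0 .
\]
The first half is the metric form of Filip's assumption A \cite{Fi}.

\subsection{The mirror quintic}\label{sec:quintic}
We take $V$ to be the third cohomology of the mirror quintic, which is a resolved quotient of $\{x_1^5+\dots+x_5^5=t\,x_1\cdots x_5\}$; see \cite{CDGP}. The base is
\[
\cM=\big[\{t\in\C:\ t^5\ne5^5\}/\boldsymbol\mu_5\big].
\]
The function $t$ is a local coordinate at every point of $\D$, and $t(o)=0$. Put
\[
q=t^{-5},\qquad\theta=q\frac{d}{dq}=-\frac t5\frac d{dt},\qquad Y=\frac1{1-5^5q},\qquad X=1-Y .
\]
The functions $X,Y$ and the vector field $\theta$ are holomorphic on $\D$ and $\Gamma$-invariant.

Let $\omega$ be the residue form and $\Omega=t\omega$. Then $\Omega(\gamma\tau)=\gamma\Omega(\tau)$. The map sending $v\in V_\C$ to its {\em period} $Q(\Omega,v)$ identifies $V_\C$ with the space of solutions of
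\begin{equation}\label{eq:PF}
\theta^4y+X\Big(2\theta^3y+\frac75\theta^2y+\frac25\theta y+\frac{24}{625}y\Big)=0 .
\end{equation}
The monodromy is maximally unipotent at $q=0$ and a transvection at $q=5^{-5}$. The monodromy group is Zariski dense in $Sp(V_\C)$ \cite{BH}. The Yukawa coupling $Q(\Omega,\theta^3\Omega)$ is a non-zero multiple of $Y$. Equivalently,
\begin{equation}\label{eq:Yuk}
Q(\omega,\partial_t^3\omega)=\frac{\mathrm{const}}{t^5-5^5},\qquad \mathrm{const}\neq0 .
\end{equation}

\begin{lemma}[cf.\ \cite{Fi}]\label{lem:A}
The mirror quintic satisfies {\rm(A)}.
\end{lemma}

\begin{proof}
By \eqref{eq:Yuk}, $\beta$ and $\sigma$ vanish nowhere. Since $\|\sigma\|$ is $\Gamma$-invariant, it remains to bound it from below near the two cusps. Let $z$ be an upper half plane coordinate at a cusp, with monodromy $e^N$ under $z\mapsto z+1$. Then $\sigma(\partial_z)$ extends to the canonical extensions of the Hodge bundles. Up to sign, its value at the cusp is the map $N\colon\operatorname{Gr}_F^2\to\operatorname{Gr}_F^1$ of the limit mixed Hodge structure.

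At both cusps the graded pieces of weights $4$ and $2$ are one dimensional, hence of types $(2,2)$ and $(1,1)$, and $N$ is an isomorphism between them. So $\sigma(\partial_z)$ maps a generator of the extended $\operatorname{Gr}_F^2$ to a generator of the extended $\operatorname{Gr}_F^1$. By the norm estimates \cite[\S6]{Sch}, \cite[\S5]{Zu}, their squared norms are comparable to $\Im z$ and $1/\Im z$ respectively. Thus $|\sigma(\partial_z)|$ is comparable to $1/\Im z$, which is the hyperbolic length of $\partial_z$.
\end{proof}

\subsection{Two Lagrangian subspaces}
The components of the two $I$-functions solve \eqref{eq:PF}. In the normalization of \cite{GJR2}, they are given by
\begin{align*}
I_0^{\GW}+\epsilon I_1^{\GW}&\equiv\sum_{d\ge0}q^{d+\epsilon}\,\frac{\prod_{m=1}^{5d}(5\epsilon+m)}{\prod_{m=1}^d(\epsilon+m)^5}\pmod{\epsilon^2},\\
I_j^{\FJ}&=-\frac15\sum_{d\ge0}\frac{t^{5d+j+1}}{(5d+j)!}\prod_{m=0}^{d-1}\Big(m+\frac{j+1}5\Big)^5\qquad(0\le j\le3).
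\end{align*}
We regard them as germs at the cusp fixed by $T$ and at $o$ respectively. For $\bullet=\GW,\FJ$, let $\Lambda_\bullet\subset V_\C$ be the plane whose periods are spanned by $I_0^\bullet$ and $I_1^\bullet$.

\begin{lemma}\label{lem:two}
We have $\Lambda_{\GW}=\ker(T-1)^2$ and $\Lambda_{\FJ}=\overline{F^2(o)}$. Both are Lagrangian.
\end{lemma}

\begin{proof}
The first equality is clear. The kernel of $(T-1)^2$ equals its image, and hence equals its own orthogonal complement.

Let $v_j$ be the vector with period $I_j^{\FJ}$. Since $I_j^{\FJ}\in t^{j+1}\C[\![t^5]\!]$, the $v_j$ are eigenvectors of the stabilizer of $o$ with distinct characters. This stabilizer preserves the Hodge decomposition at $o$, so each $v_j$ lies in a Hodge line. By \eqref{eq:Yuk}, the vectors $\omega,\dots,\partial_t^{m-1}\omega$ span $F^{4-m}$. Therefore $Q(\omega,v)$ vanishes to order at least $m$ at $o$ if and only if $v\in F^m(o)$. For $v_j$ the order is exactly $j$, so $v_j\in V^{j,3-j}$.
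\end{proof}

\section{Opposite subspaces}

\subsection{The complex conjugate subspace is opposite everywhere}

\begin{theorem}\label{thm:opp}
Assume {\rm(A)}. Then $F^2(\tau)\cap\overline{F^2(\tau')}=0$ for all $\tau,\tau'\in\D$.
\end{theorem}

\begin{proof}
In this proof we give $\D$ the metric $|\sigma|^2$. By (A) it is complete, and $|\beta|\le C|\sigma|$ for a constant $C$. The map $\sigma\colon T\D\to\operatorname{Hom}(V^{2,1},V^{1,2})$ is now a holomorphic isometry of line bundles, so it intertwines the Levi-Civita and Chern connections. Hence, along a unit speed geodesic, the coefficient $\sigma$ in \eqref{eq:GM} is a constant of modulus one.

Suppose that $0\ne v\in F^2(\tau)\cap\overline{F^2(\tau')}$.

\medskip\noindent{\bf Step 1.}
At any point of $\D$ write $v=\sum v_pe_p$. Then $\bar v=\sum\bar v_{3-p}e_p$, and the coordinates of $v\wedge\bar v$ are $m_{pq}=v_p\bar v_{3-q}-v_q\bar v_{3-p}$. Put
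\begin{align*}
a&=m_{01}=v_0\bar v_2-v_1\bar v_3,&
c&=m_{12}+m_{03}=|v_0|^2+|v_1|^2-|v_2|^2-|v_3|^2,\\
b&=-m_{02}=v_2\bar v_3-v_0\bar v_1,&
h&=m_{12}-m_{03}=|v_3|^2-|v_2|^2+|v_1|^2-|v_0|^2 .
\end{align*}
The quantities $|a|,|b|,c,h$ do not depend on the frame, so they are functions on $\D$. Since $v$ is constant, \eqref{eq:GM} gives
\[
\dot v_0=-\beta v_1,\quad\dot v_1=-\bar\beta v_0-\sigma v_2,\quad\dot v_2=-\bar\sigma v_1-\beta v_3,\quad\dot v_3=-\bar\beta v_2 .
\]
Noting that $m_{23}=\bar a$ and $m_{13}=-\bar b$, we obtain
\begin{equation}\label{eq:ode}
\dot a=\sigma b,\qquad\dot b=\bar\sigma a+\beta c,\qquad\dot c=4\Re(\bar\beta b),\qquad\dot h=0 .
\end{equation}
Let $\kappa$ be the constant $|h|/2$. The Pl\"ucker relation $m_{01}m_{23}-m_{02}m_{13}+m_{03}m_{12}=0$ reads
\begin{equation}\label{eq:pl}
|a|^2=\kappa^2+|b|^2-\frac{c^2}4 .
\end{equation}
We have $v_0=v_1=0$ at $\tau$, and $v_2=v_3=0$ at $\tau'$. Therefore
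\begin{equation}\label{eq:signs}
a(\tau)=a(\tau')=0,\qquad c(\tau)<0<c(\tau').
\end{equation}

\medskip\noindent{\bf Step 2.}
We claim that $Z_\delta=\{|a|^2\le\kappa^2+\delta^2\}$ is connected for every $\delta>0$. On $\{|a|>\kappa\}$ the function $|a|$ is smooth. Since $\sigma$ is complex linear in the velocity, \eqref{eq:ode} shows that its gradient has length $|b|$. By \eqref{eq:pl} this length is at least $(|a|^2-\kappa^2)^{1/2}$.

Along the vector field $-\nabla|a|/|b|^2$ the function $|a|$ decreases at unit rate. The speed is at most $1/\delta$ until the trajectory reaches $Z_\delta$. By completeness, the trajectory from any point $x\notin Z_\delta$ does reach $Z_\delta$, at time $|a|(x)-(\kappa^2+\delta^2)^{1/2}$. This defines a continuous retraction of $\D$ onto $Z_\delta$, and the claim follows.

\medskip\noindent{\bf Step 3.}
Suppose that $\kappa=0$. This is the case treated in \cite{Fi}. By \eqref{eq:pl} and \eqref{eq:signs} we have $b(\tau)\ne0$, so $\tau$ is an isolated zero of $a$. Choose a small circle around $\tau$ on which $a$ has no zero and which separates $\tau$ from $\tau'$. For small $\delta$ this circle is disjoint from $Z_\delta$. As $\tau,\tau'\in Z_\delta$, this contradicts Step 2.

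\medskip\noindent{\bf Step 4.}
Suppose that $\kappa>0$, and rescale $v$ so that $\kappa=1$. Let $0<r<1$ and $\delta=r^2$. By Step 2 and \eqref{eq:signs}, there is a point $x\in Z_\delta$ with $c(x)=0$. By \eqref{eq:pl},
\[
|b(x)|\le r^2,\qquad1\le|a(x)|^2\le1+r^4 .
\]
Follow any unit speed geodesic from $x$ for times $0\le s\le r$. All implied constants below depend only on $C$.

By \eqref{eq:ode} and Gronwall's inequality, $a,b,c$ are $O(1)$. Hence $a(s)=a(0)+O(r)$ and $c(s)=O(r)$. Since $\sigma$ is constant, the second equation in \eqref{eq:ode} gives
\[
b(s)=s\,\bar\sigma\,a(0)+O(r^2).
\]
The third equation now gives $c(s)=O(r^2)$. Substituting in \eqref{eq:pl}, we find
\[
|a(r)|^2=1+r^2+O(r^3).
\]
Choose $r$ so small that $|a(r)|^2>1+r^4$ and that $|a(s)|\ge1/2$ for $s\le r$. By the Hopf--Rinow theorem, the metric sphere of radius $r$ about $x$ is then disjoint from $Z_\delta$, and $\tau$ lies outside it. So this sphere separates the points $x$ and $\tau$ of $Z_\delta$. This contradicts Step 2.
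\end{proof}

\subsection{Globally opposite subspaces}
Let $W\subset\bigwedge^2V_\C$ be the kernel of contraction with $Q$. It has dimension five and contains the Pl\"ucker vectors of all Lagrangians. The wedge product defines a $\Gamma$-invariant non-degenerate symmetric form $\langle\ ,\ \rangle$ on $W$. Two Lagrangians are transverse exactly when their Pl\"ucker vectors have non-zero pairing. Put
\[
\cK=\{\Lambda\in\Lag:\ \Lambda\text{ is opposite at every }\tau\in\D\},\qquad\varphi(\tau')=\overline{F^2(\tau')} .
\]

\begin{proposition}\label{prop:K}
Assume {\rm(A)}.
\begin{enumerate}
\item The Pl\"ucker vectors of the $F^2(\tau)$ span $W$, and so do those of the $\varphi(\tau')$.
\item The set $\cK$ is compact and $\Gamma$-invariant. The map $\varphi$ is anti-holomorphic and equivariant, and takes values in $\cK$.
\item Suppose that $T\in\Gamma$ is maximally unipotent on $V$. Then $T^n\Lambda\to\ker(T-1)^2$ as $n\to\pm\infty$, for every $\Lambda\in\Lag$. In particular $\ker(T-1)^2$ lies in the closure of $\varphi(\D)$, and hence in $\cK$.
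\end{enumerate}
\end{proposition}

\begin{proof}
(1) Work at a point where $\beta\sigma\ne0$. Up to non-zero factors, the Higgs field maps
\[
e_3\wedge e_2\ \mapsto\ e_3\wedge e_1\ \mapsto\ e_2\wedge e_1+e_3\wedge e_0\ \mapsto\ e_2\wedge e_0\ \mapsto\ e_1\wedge e_0 .
\]
So a holomorphic Pl\"ucker vector $e(\tau)$ of $F^2(\tau)$ and its first four derivatives are linearly independent. The second assertion follows by conjugation.

(2) In view of Theorem \ref{thm:opp}, only the closedness of $\cK$ needs proof. Let $\lambda_n\to\lambda\neq0$, where the $\lambda_n$ are Pl\"ucker vectors of points of $\cK$. The holomorphic functions $\langle\lambda_n,e(\tau)\rangle$ have no zeros. Their limit $\langle\lambda,e(\tau)\rangle$ is not identically zero by (1). By Hurwitz's theorem it has no zeros.

(3) The operator $N=\log T$ acts on $W$ as a single Jordan block. For $\lambda\ne0$, the leading coefficient of the polynomial $T^n\lambda=\sum_jn^jN^j\lambda/j!$ is killed by $N$. So the lines $\C T^n\lambda$ converge to the unique $T$-invariant line in $W$. This is the Pl\"ucker line of the $T$-invariant Lagrangian $\ker(T-1)^2$.
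\end{proof}

\section{Averaging over the monodromy group}

\subsection{The mean value theorem}
For a function $u$ on $\Gamma$, let $\Av_Ru(\gamma)$ be its mean over $\Gamma_R(\tau')$. Note that $\Gamma_R(\tau')$ is stable under inversion.

\begin{theorem}\label{thm:mean}
Assume {\rm(A)}. Let $\Lambda\in\cK$ and $\tau'\in\D$, and let $\Phi$ be holomorphic on a neighbourhood of $\cK$ in $\Lag$. Then
\[
\lim_{R\to\infty}\Av_R\Phi(\gamma\Lambda)=\Phi\big(\overline{F^2(\tau')}\big).
\]
\end{theorem}

We use the disc model with $\tau'=0$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:count}
Let $f$ be a bounded holomorphic function on $\D$.
\begin{enumerate}
\item[(a)] $\Av_Rf(\gamma0)\to f(0)$ as $R\to\infty$.
\item[(b)] $\Av_R|f(\gamma\tau_1)-f(\gamma0)|^2\to0$ as $R\to\infty$, for each $\tau_1\in\D$.
\item[(c)] If $f$ has no zeros, then the proportion of $\gamma\in\Gamma_R(0)$ with $|f(\gamma0)|<\epsilon$ tends to $0$ as $\epsilon\to0$, uniformly in $R\ge1$.
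\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
The function $\Phi\circ\varphi$ is anti-holomorphic, and it is bounded because $\cK$ is compact. Part (a), applied to its conjugate, gives
\begin{equation}\label{eq:first}
\Av_R\Phi(\varphi(\gamma0))\to\Phi(\varphi(0)).
\end{equation}
We will show that $\gamma\Lambda$ is close to $\varphi(\gamma0)$ for most $\gamma$.

Fix a Pl\"ucker vector $\eta$ of $F^2(0)$. For $\Lambda'\in\cK$, let $[\Lambda']\in W$ be its Pl\"ucker vector, normalized by $\langle[\Lambda'],\eta\rangle=1$. This embeds $\cK$ as a compact subset of $W$. Thus
\[
e(\tau)=\overline{[\varphi(\tau)]}
\]
is a bounded holomorphic Pl\"ucker vector of $F^2(\tau)$. The function $\ell(\tau)=\langle[\Lambda],e(\tau)\rangle$ is bounded and holomorphic. It has no zeros, since $\Lambda\in\cK$.

By Proposition \ref{prop:K}(1), we can write $[\Lambda]=\sum_{i=1}^5c_i[\varphi(\tau_i)]$. Apply $\gamma$ and normalize again. As $\gamma^{-1}\eta$ is proportional to $e(\gamma^{-1}0)$, the result is
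\[
[\gamma\Lambda]=\sum_{i=1}^5k_i(\gamma)\,[\varphi(\gamma\tau_i)],\qquad
k_i(\gamma)=c_i\,\frac{\langle[\varphi(\tau_i)],e(\gamma^{-1}0)\rangle}{\ell(\gamma^{-1}0)} .
\]
Pairing with $\eta$ shows that $\sum k_i(\gamma)=1$. The numerators are bounded. Hence, for a conjugation invariant norm on $W$ and a constant $C$ independent of $\gamma$,
\[
\big|[\gamma\Lambda]-[\varphi(\gamma0)]\big|\le\frac C{|\ell(\gamma^{-1}0)|}\sum_{i=1}^5\big|e(\gamma\tau_i)-e(\gamma0)\big| .
\]
By (c) and the symmetry $\gamma\mapsto\gamma^{-1}$, the first factor is bounded outside an arbitrarily small proportion of $\Gamma_R(0)$. By (b), the second factor tends to $0$ in mean square. So for every $\epsilon>0$, the proportion of $\gamma$ for which the left side exceeds $\epsilon$ tends to $0$. Since $\Phi$ is bounded and uniformly continuous on $\cK$, the theorem follows from \eqref{eq:first}.
\end{proof}

\begin{corollary}\label{cor:mean}
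Assume {\rm(A)}. Let $\cA$ be a reduced amplitude, let $\Lambda\in\cK$, and put $f(\tau)=\cA(\tau,\Lambda)$. Then $f$ is holomorphic on $\D$, and its $\Gamma$-translates are uniformly bounded on compact sets. For every centre $\tau'$,
\[
\lim_{R\to\infty}\Av_Rf(\gamma\tau)=\cA\big(\tau,\overline{F^2(\tau')}\big)
\]
locally uniformly in $\tau$.
\end{corollary}

\begin{proof}
The function $\cA$ is defined and continuous on $\D\times\cK$, and $f(\gamma\tau)=\cA(\tau,\gamma^{-1}\Lambda)$. This gives the first two assertions. Theorem \ref{thm:mean} with $\Phi=\cA(\tau,\cdot)$ gives pointwise convergence. Vitali's theorem makes it locally uniform.
\end{proof}

\subsection{Lattices}\label{sec:lattice}
We return to the setting of Section 2, with any weight and any base. Let $G$ be the identity component of $\operatorname{Aut}(V,Q)$. Assume that $G$ is semisimple without compact factors, and that the monodromy group meets $G$ in a lattice $\Gamma'$. Let $U$ be a real filtration which is opposite at some point. The weight filtration at a large complex structure limit, suitably indexed, is an example.

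Fix $\tau'\in\widetilde\cM$. The Hodge metric at $\tau'$ determines a maximal compact subgroup $H\subset G$. Let $\Gamma'_R$ consist of the elements of $\Gamma'$ which move the base point of $G/H$ by less than $R$. The group $H$ contains the {\em Hodge circle}, which acts on $V^{p,q}(\tau')$ by $e^{is(p-q)}$.

The orbit $GU$ meets $\Opp(\tau')$, because all the $F^\bullet(\tau)$ lie in one $G$-orbit. Choose a continuous function $\chi\ge0$ with compact support in $\Opp(\tau')$ which is invariant under the Hodge circle and is not identically zero on $GU$. We extend it by zero.

\begin{theorem}\label{thm:lattice}
For every amplitude $\cA$, uniformly for $\tau$ near $\tau'$,
\[
\lim_{R\to\infty}\frac{\sum_{\gamma\in\Gamma'_R}\chi(\gamma U)\,\cA(\tau,\gamma U)}{\sum_{\gamma\in\Gamma'_R}\chi(\gamma U)}=\cA\big(\tau,\overline{F^\bullet(\tau')}\big).
\]
\end{theorem}

By \eqref{eq:translate}, the left side is a mean of branches of one holomorphic limit. The weights do not depend on $\cA$.

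\begin{proof}
Gorodnik and Maucourant \cite{GM} proved that every orbit of a lattice in the Furstenberg boundary of $G$, averaged over $\Gamma'_R$, equidistributes for the $H$-invariant probability measure. The stabilizer of $U$ is parabolic, so $GU$ is a quotient of this boundary. Hence the points $\gamma U$ equidistribute for the $H$-invariant probability measure $\mu$ on $GU$.

Let $\Phi$ be holomorphic on $\Opp(\tau')$. In the coordinates \eqref{eq:cell}, the Hodge circle acts linearly with positive weights. So the mean of $\Phi$ over each orbit of the circle is its value at the origin. Since $\chi\mu$ is invariant under the circle,
\[
\int\chi\Phi\,d\mu=\Phi\big(\overline{F^\bullet(\tau')}\big)\int\chi\,d\mu,\qquad\int\chi\,d\mu>0 .
\]
Both $\chi$ and $\chi\Phi$ are continuous on $GU$, so the weighted means of $\Phi$ converge to $\Phi(\overline{F^\bullet(\tau')})$.

Apply this to each Taylor coefficient of $\cA(\tau,\cdot)$ at $\tau=\tau'$. As $\chi$ has compact support, the weighted means of $\cA$ are uniformly bounded on a neighbourhood of $\tau'$. Convergence of the Taylor coefficients then implies uniform convergence on a smaller neighbourhood.
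\end{proof}

\begin{remark}
Seven of the fourteen hypergeometric Calabi--Yau families satisfy (A) \cite{Fi}. The other seven have arithmetic monodromy \cite{SV,Si}, so Theorem \ref{thm:lattice} applies to them. For these, \eqref{eq:key} is false. Otherwise the proof of Proposition \ref{prop:K} would show that $\cK$ contains the closure of the orbit of a real Lagrangian, and hence all real Lagrangians. But the real Lagrangian spanned by $e_3+e_2$ and its conjugate meets $F^2$.
\end{remark}

\section{Mirror symmetry for the quintic threefold and the quintic singularity}

\subsection{The potentials}
We return to \S\ref{sec:quintic}. Let $N_{g,d}$ be the GW invariants of the quintic threefold. Let $\Theta_{g,n}$ be the FJRW invariant of $(x_1^5+\dots+x_5^5,\langle J\rangle)$ with $n$ insertions from the sector $J^2$, normalized as in \cite[\S2.1]{GJR2}. Put
\[
\cF_g^{\GW}(x)=-\frac{25}{12}\delta_{g,1}\,x+\sum_dN_{g,d}\,e^{dx},\qquad\cF_g^{\FJ}(x)=\sum_n\Theta_{g,n}\frac{x^n}{n!},
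\]
with unstable terms omitted. We evaluate $\cF^\bullet_g$ at $x=I_1^\bullet/I_0^\bullet$ and set
\begin{equation}\label{eq:P}
P_g^\bullet=(5Y)^{g-1}(I_0^\bullet)^{2-2g}\,\cF_g^\bullet\quad(g\ge2),\qquad
P_1^\bullet=\theta\Big(\cF_1^\bullet+\frac{28}3\log I_0^\bullet\Big).
\end{equation}

The {\em generators} of a pair $(y_0,y_1)$ of solutions of \eqref{eq:PF} are
\[
A=\theta\log\theta(y_1/y_0),\qquad B_p=\theta^py_0/y_0\quad(p=1,2,3).
\]
We use the following known results.

\begin{theorem}\label{thm:input}
For each $g\ge1$ there is a polynomial $\mathsf P_g\in\Q[A,B_1,B_2,B_3,X]$ with these properties.
\begin{enumerate}
\item[(a)] Its value on the generators of $(I_0^{\GW},I_1^{\GW})$ is $P_g^{\GW}$.
\item[(b)] It is annihilated by
\[
\partial_{B_1}-2\partial_A+(A+2B_1)\partial_{B_2}+\Big((B_1-X)(A+2B_1)-B_2-\frac25X\Big)\partial_{B_3}.
\]
\item[(c)] Its value on the generators of $(I_0^{\FJ},I_1^{\FJ})$ is $P_g^{\FJ}$.
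\end{enumerate}
\end{theorem}

For $g=1$ these are the formulas of Zinger \cite{Zi} and Guo--Ross \cite{GR}, with
\[
\mathsf P_1=-\frac12(A+2B_1)-\frac{X+25}{12}.
\]
For $g\ge2$, part (a) is the main theorem of \cite{CGL1}. Part (b) is the second Yamaguchi--Yau equation, proved in \cite[\S7]{CGL2}. Part (c) is \cite[Theorem 1.1]{GJR2}, whose generators differ from ours by an invertible substitution over $\Q[Y^{\pm1/5}]$.

These references all concern the same polynomial, because (a) determines it. Indeed, at a point with $t\neq0$, the generators are coordinates on an open subset of the variety of isotropic flags $\C y_0\subset\C y_0+\C y_1$. Every monodromy orbit is Zariski dense in that variety. So the GW generators are algebraically independent over $\C(q)$.

Following \cite{YY}, the {\em BCOV amplitude} is the value of $\mathsf P_g$ on the non-holomorphic generators
\begin{equation}\label{eq:nonhol}
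A=\theta\log(\theta\bar\theta K),\qquad B_p=e^{K}\theta^pe^{-K},\qquad\text{where } e^{-K}=|Q(\Omega,\overline\Omega)| .
\end{equation}

\subsection{The potentials as one amplitude}

\begin{proposition}\label{prop:amp}
For each $g\ge1$ there is a reduced amplitude $\cA_g$ such that
\[
P_g^{\GW}(\tau)=\cA_g(\tau,\Lambda_{\GW}),\qquad P_g^{\FJ}(\tau)=\cA_g(\tau,\Lambda_{\FJ}),
\]
and $\cA_g(\tau,\overline{F^2(\tau)})$ is the BCOV amplitude.
\end{proposition}

\begin{proof}
For two solutions of \eqref{eq:PF} put $p_{ij}=\theta^iy_0\,\theta^jy_1-\theta^jy_0\,\theta^iy_1$ and
\[
E=p_{03}-p_{12}+Xp_{02}+\frac25Xp_{01}.
\]
Using \eqref{eq:PF} and $\theta X=X(1-X)$, we get $\theta E=-XE$. Also $\theta Y=-XY$. So $E/Y$ is a constant skew form on $V_\C$. It is $\Gamma$-invariant, and hence a multiple of $Q$. Thus $E=0$ whenever $y_0,y_1$ span the periods of a Lagrangian $\Lambda$.

For such a basis put
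\[
S_1=p_{02}/p_{01},\qquad S_2=p_{12}/p_{01},\qquad S_3=p_{13}/p_{01}.
\]
These depend only on $(\tau,\Lambda)$ and are $\Gamma$-invariant. The function $p_{ij}$ is the pairing, under $\bigwedge^2Q$, of $\theta^i\Omega\wedge\theta^j\Omega$ with a Pl\"ucker vector of $\Lambda$. Since $\Omega=t\omega$, each $\theta^i\Omega\wedge\theta^j\Omega$ is divisible by $t^3$, and $\Omega\wedge\theta\Omega=-\frac15t^3\,\omega\wedge\partial_t\omega$. By \eqref{eq:Yuk}, $\omega$ and $\partial_t\omega$ span $F^2$. So $t^{-3}p_{01}\ne0$ when $\Lambda$ is opposite at $\tau$. Therefore $S_1,S_2,S_3$ are reduced amplitudes.

To compare them with the generators at a general point, normalize so that $y_0=1$, $y_1=0$ and $\theta y_1=1$ there. Then $\theta^2y_1=A+2B_1$ and $\theta^3y_1=p_{03}$. With $E=0$ this gives
\[
A=S_1-2B_1,\qquad B_2=B_1S_1-S_2,\qquad B_3=B_1\Big(S_2-XS_1-\frac25X\Big)-S_3 .
\]
This is an invertible polynomial change of variables. In the variables $(B_1,S_1,S_2,S_3,X)$, the operator in Theorem \ref{thm:input}(b) is $\partial_{B_1}$. So $\mathsf P_g$ is a polynomial in $S_1,S_2,S_3,X$, and it defines a reduced amplitude $\cA_g$. The two displayed equalities of the proposition are now parts (a) and (c) of that theorem.

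Finally, if $t(\tau')\neq0$, the periods of $\overline{F^2(\tau')}$ have the basis
\[
y_0=Q\big(\Omega(\tau),\overline{\Omega(\tau')}\big),\qquad y_1=Q\big(\Omega(\tau),\overline{\theta\Omega(\tau')}\big).
\]
At $\tau=\tau'$ we have $\theta^py_0/y_0=e^K\theta^pe^{-K}$ and $\theta^p(y_1/y_0)=-\theta^p\bar\theta K$. So the generators of this pair are \eqref{eq:nonhol}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition (A) holds by Lemma \ref{lem:A}. By Lemma \ref{lem:two} and Proposition \ref{prop:K}, both $\Lambda_{\GW}$ and $\Lambda_{\FJ}=\varphi(o)$ lie in $\cK$. Apply Corollary \ref{cor:mean} to the amplitude $\cA_g$ of Proposition \ref{prop:amp}. This proves (1), and it proves (3) with
\[
\widehat P_g(\tau,\tau')=\cA_g(\tau,\varphi(\tau')).
\]
Taking $\tau'=o$ gives the first formula in (2). The second follows from Proposition \ref{prop:K}(3), since $P_g^{\FJ}(T^n\tau)=\cA_g(\tau,T^{-n}\Lambda_{\FJ})$.

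For (4), let $\Psi(\Lambda)\in\C^{N^2}$ list the first $N$ Taylor coefficients at $o$ of $\cA_g(\cdot,\Lambda)$, for $1\le g\le N$. The map $\Psi$ is holomorphic near $\cK$. By \eqref{eq:translate}, we must show that $\Psi(\Lambda_{\FJ})$ lies in the convex hull of $\Psi(\Gamma\Lambda_{\GW})$.

Suppose that it does not. By the separation theorem, there is a real affine function $L$ on $\C^{N^2}$ such that
\[
L\Psi\ge0\ \text{ on }\Gamma\Lambda_{\GW},\qquad L\Psi(\Lambda_{\FJ})\le0,
\]
and $L\Psi$ is not identically zero on $\Gamma\Lambda_{\GW}\cup\{\Lambda_{\FJ}\}$. The function $L\Psi\circ\varphi$ is harmonic on $\D$. It is non-negative, by Theorem \ref{thm:mean} applied at every centre, and it is non-positive at $o$. So it vanishes identically. Hence $L\Psi$ vanishes on the closure of $\varphi(\D)$. This closure contains $\Lambda_{\FJ}$ and, by Proposition \ref{prop:K}(3), the orbit $\Gamma\Lambda_{\GW}$. This is a contradiction.
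\end{proof}

\begin{remark}
Reduced amplitudes form an algebra. The mean in Theorem \ref{thm:main} is therefore multiplicative: the mean of a product of potentials is the product of their means. In particular, parts (2) and (3) also hold for each coefficient of the partition function $\exp\big(\sum_{g\ge2}\hbar^{g-1}P_g\big)$.
\end{remark}

\appendix
\section{A proof of Lemma \ref{lem:count}}\label{app}

We use the lattice point theorem for Fuchsian groups of finite covolume \cite{Ni,GO}. It states that $|\Gamma_R(0)|$ is asymptotic to a positive multiple of $e^R$, and that the points $\gamma0$ with $\gamma\in\Gamma_R(0)$ equidistribute to the rotation invariant measure on the unit circle.

Let $B(x,\rho)$ denote a hyperbolic ball. For fixed $\rho$, the balls $B(\gamma0,\rho)$ with $\gamma\in\Gamma_R(0)$ have bounded overlap. They lie in $B(0,R+\rho)$, whose area is $O(|\Gamma_R(0)|)$. If $u\ge0$ is subharmonic, then $u(\gamma0)$ is at most the hyperbolic mean of $u$ over $B(\gamma0,1)$. Hence there is a constant $C$, depending only on $\Gamma$ and the centre, such that for $R\ge1$
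\begin{equation}\label{eq:sub}
\Av_Ru(\gamma0)\le C\sup_{r<1}\frac1{2\pi}\int_0^{2\pi}u(re^{is})\,ds .
\end{equation}
Write $f=\sum f_n\tau^n$. Since $f$ is bounded, $\sum|f_n|^2<\infty$.

\smallskip
(a) For a polynomial, the claim follows from equidistribution. For the tail $f_{>m}=\sum_{n>m}f_n\tau^n$, the estimate \eqref{eq:sub} gives
\[
\Av_R|f_{>m}(\gamma0)|^2\le C\sum_{n>m}|f_n|^2 .
\]
This tends to $0$ as $m\to\infty$, uniformly in $R$.

\smallskip
(b) Fix $\rho>\operatorname{dist}(0,\tau_1)$. By Cauchy's estimate for $f\circ\gamma$ and the conformal invariance of the Dirichlet integral,
\[
|f(\gamma\tau_1)-f(\gamma0)|^2\le C'\int_{B(\gamma0,\rho)}|f'|^2\,dx\,dy,
\]
with $C'$ independent of $\gamma$. The ball $B(0,R+\rho)$ has Euclidean radius $r=\tanh\frac{R+\rho}2$, and $1/|\Gamma_R(0)|=O(1-r)$. So the mean in (b) is at most a constant times
\[
(1-r)\int_{|\tau|<r}|f'|^2\,dx\,dy=\pi\sum_n n(1-r)r^{2n}|f_n|^2 .
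\]
The factor $n(1-r)r^{2n}$ is at most $1$, and for each $n$ it tends to $0$ as $r\to1$. The sum therefore tends to $0$ by dominated convergence.

\smallskip
(c) We may assume that $|f|\le1$. Then $u=-\log|f|$ is non-negative and harmonic, so \eqref{eq:sub} gives $\Av_Ru(\gamma0)\le Cu(0)$. For $\epsilon<1$, the proportion in question is at most $Cu(0)/\log(1/\epsilon)$. \qed

\end{document}
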